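\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\per}{\mathtt{per}}
\newcommand{\size}{\mathtt{size}}
\newcommand{\cross}{\mathtt{cross}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{property}{Property}

\begin{document}

\title{Doubly logarithmic approximation of\\ macro schemes and string attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A bidirectional macro scheme compresses a string by copying each phrase from anywhere else in the string. The size $b$ of a smallest scheme is an asymptotic lower bound on the number of LZ77 factors, on the number of BWT runs, and on the size of grammars and of the CDAWG. Finding a smallest scheme has been known to be NP-hard since 1982, and the best polynomial-time algorithms lose a factor $\Theta(\log n)$ on strings of length $n$. We give a randomized polynomial-time algorithm that builds a scheme with $O(b(\log\log n)^2)$ phrases for every string. It draws a single random set of substring equalities, from a distribution found by reweighting, and this one set serves all $\log n$ length scales of the string. We also approximate the smallest string attractor within a factor $O(\log\log n)$, improving on $O(\log n)$.
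\end{abstract}

\section{Introduction}

An index for a highly repetitive string is only as small as the compressor underneath it. Belazzougui et al.\ \cite{composite} built indexes that depend on several compressors at once, and they compared the number $z$ of LZ77 factors, the number $r$ of BWT runs, and the size of the compact directed acyclic word graph (CDAWG). Later work found a common lower bound for these measures and for the size of grammars: all of them are $\Omega(b)$, where $b$ is the size of a smallest \emph{bidirectional macro scheme} \cite{SS82,GNP18,NOP21} (see \cite{survey} for a survey, and Section \ref{sec:prelim} for definitions). Computing $b$ is NP-hard \cite{Gallant}, so one would like to know how close an efficient compressor can get to it. We show that a scheme with $O(b(\log\log n)^2)$ phrases can be built in randomized polynomial time, for every string of length $n$ over any alphabet.

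The ratio is exponentially smaller than that of earlier algorithms. LZ77 guarantees $O(b\log(n/b))$ phrases, and on Fibonacci strings it does lose a factor $\Theta(\log n)$ \cite{GNP18,NOP21}. Shibata and Bannai \cite{SB26b} recently obtained ratio $O(\log n)$ from a greedy algorithm, and constant ratios in exponential time. We know of no sublogarithmic guarantee for the bidirectional parsers that have been proposed for practical use \cite{NOP21,LZRR,Russo}.

The logarithm in the earlier bounds comes from spending $O(b)$ new phrases on each of $\log n$ length scales. We work with systems of substring equations, which have the same power as macro schemes \cite{SB26a}, and we pay for a single random sample of equations. Moving from long to short substrings, we collect facts that the sample implies with high probability. The facts depend on the distribution of the sample and not on its outcome, so the same sample can be used again at the next scale. The few facts that it misses are added explicitly. If no useful fact can be found, we obtain a way to improve the distribution, as in the reweighting method of Clarkson \cite{Clarkson} and of Br\"onnimann and Goodrich \cite{BG}. Periodic substrings need a separate argument, since the sample can force a short period without forcing any particular one. The descent through scales is related to block trees \cite{blocktrees}, and the special role of periodic parts is familiar from the study of systems of partial isometries \cite{GLP}.

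We also consider the size $\gamma=O(b)$ of a smallest \emph{string attractor}. Kempa and Prezza \cite{KP18} proved that computing $\gamma$ is NP-hard, and gave an $O(\log n)$-approximation. We reduce the ratio to $O(\log\log n)$, by bringing the problem into the range of the techniques of Aronov, Ezra and Sharir for hitting boxes \cite{AES}. We do not optimize the running time of either algorithm, and we leave open whether constant ratios are possible.

\section{Preliminaries}\label{sec:prelim}

Let $T[1..n]$ be a string with $\sigma$ distinct letters, where $n$ exceeds a suitable constant. Logarithms are binary, and $L=\lceil\log n\rceil$. A \emph{macro scheme} cuts $T$ into phrases. Each phrase is either an explicit letter or a copy of another occurrence of the same substring, and following the copies from any position must lead to an explicit letter. The smallest number of phrases is $b$, and $b\ge\sigma$. A position \emph{covers} a substring $W$ if it lies in an occurrence of $W$. An \emph{attractor} is a set of positions that together cover all nonempty substrings, and $\gamma$ is its smallest size.

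Until Section \ref{sec:attractors} we regard strings of length $n$ as circular. An \emph{arc} is a sequence of consecutive positions, and the \emph{$\ell$-gram} of $V$ at $x$ is $V[x..x+\ell)$. We write $\per(W)$ for the smallest period of a substring $W$. The theorem of Fine and Wilf \cite{FW} says that a string with periods $p,q$ and length at least $p+q$ has period $\gcd(p,q)$. It has the following standard consequence:

\begin{property}\label{prop:fw}
If $\per(W)\le\lambda/2$, every substring of $W$ of length at least $\lambda$ has smallest period $\per(W)$. Every period of $W$ that is at most $|W|/2$ is a multiple of $\per(W)$.
\end{property}

We identify strings of length $n$ that differ by a renaming of letters, and we write $V\preceq V'$ if $V[x]=V[y]$ implies $V'[x]=V'[y]$. In this case every substring of $V$ has a well-defined \emph{image} in $V'$. Let $T_0$ be the string with $n$ distinct letters. An \emph{equation} is a triple $e=(i,j,\ell)$ with $i\ne j$, $1\le\ell\le n$ and $T[i..i+\ell)=T[j..j+\ell)$. A string $V$ \emph{satisfies} $e$ if the same equality holds in $V$. There are at most $n^3$ equations, and we assume that there is at least one, since otherwise $b=n$.

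For $V\preceq T$ and a set $E$ of equations, $V+E\preceq T$ is the string obtained from $V$ by merging only those letters that must be merged to satisfy $E$. We call $E$ \emph{complete} if $T_0+E=T$. The \emph{$\lambda$-edges} of $(i,j,\ell)$ are the pairs $\{i+h,j+h\}$ with $0\le h\le\ell-\lambda$. They join positions that have the same $\lambda$-gram in every string that satisfies the equation.

\subsection{Relationships among macro schemes, equations, and distinct substrings}

Let $E^*$ be the set of equations given by the copy phrases of a smallest macro scheme. It is complete, and $|E^*|\le b$. It also connects longer substrings:

\begin{lemma}\label{lem:components}
For every $\lambda\le n$, the $\lambda$-edges of $E^*$ form a graph on $[1..n]$ with at most $b\lambda$ components. In particular, $T$ has at most $b\lambda$ distinct $\lambda$-grams.
\end{lemma}
\begin{proof}
At most $b\lambda$ arcs $[x..x+\lambda)$ contain the first position of a phrase. Any other such arc lies inside a copy phrase, so a $\lambda$-edge joins $x$ to its source. Following sources leads to an explicit letter, hence every component contains a position of the first kind.
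\end{proof}

Conversely, Shibata and Bannai \cite{SB26a} showed that equations can be turned into phrases. The appendix gives a short proof of the form that we need.

\begin{lemma}\label{lem:convert}
A complete set $E$ can be converted in polynomial time into a macro scheme with at most $12|E|+2\sigma+1$ phrases.
\end{lemma}

The next lemma bounds the number of equations of similar length that can each add something new to a small region. It makes no assumption on periodicity.

\begin{lemma}\label{lem:steps}
Let $\lambda\le n/2$ be even, let $X$ be contained in $m$ arcs of length $\lambda/2$, and let $V_0\preceq\dots\preceq V_s$. Suppose that for every $i\ge1$ there are $x,y\in X$ such that the $\lambda$-grams at $x$ and $y$ differ in $V_{i-1}$, and the $2\lambda$-grams at $x-\lambda/2$ and $y-\lambda/2$ are equal in $V_i$. Then $s\le2mL$.
\end{lemma}
\begin{proof}
Let $X'=\{x-h:x\in X,\ 0\le h\le\lambda/2\}$, so that $|X'|\le m\lambda$. Group the positions of $X'$ by their $(3\lambda/2)$-grams in $V_i$. Sum, over all positions of $X'$, the logarithm of the size of their group. This sum lies between $0$ and $m\lambda L$, and none of its terms decreases with $i$.

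For every $h\in[0..\lambda/2]$, step $i$ merges the groups of $x-h$ and $y-h$, which were distinct. If their sizes were $u$ and $v$, the terms of these two positions grow by at least $\log((u+v)^2/(uv))\ge2$ in total. A position appears in at most two such pairs, so the sum grows by more than $\lambda/2$.
\end{proof}

\subsection{Samples, tests, and claims}\label{sec:claims}

Fix an integer $k$ with $b\le k\le2b$. The algorithm will try all powers of two. We keep a positive weight for every equation, initially one, and a \emph{draw} picks an equation with probability proportional to its weight. A \emph{test} assigns a number $a_e\in[0,1]$ to every equation, in such a way that $\sum_{e\in E^*}a_e\ge1$. It \emph{fails} if the expectation of $a_e$ over a draw is less than $1/(2k)$. Given a failing test, we multiply the weight of every $e$ by $1+a_e$. The usual argument \cite{Clarkson,BG} bounds the number of updates:

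\begin{lemma}\label{lem:weights}
The weights are updated $O(k\log n)$ times.
\end{lemma}
\begin{proof}
After $u$ updates the total weight is at most $n^3\exp(u/(2k))$. Every update at least doubles the product of the weights in $E^*$, so some weight is at least $2^{u/k}$. The claim follows since $\ln2>1/2$.
\end{proof}

We use the parameters
\[
M=12k,\qquad P=L^3,\qquad H=8L^{14},\qquad \eta=L^{-13},\qquad t=\lceil c\log L\rceil,
\]
where $c$ is a sufficiently large constant. A \emph{batch} is a sequence of $kt$ independent draws, and a \emph{sample} is a sequence of $t$ independent batches. Thus a sample has $O(k(\log\log n)^2)$ equations.

An event that depends on a sample is \emph{likely} if it occurs with probability at least $1-\eta/2$. If an event is preserved by adding equations, and a single batch produces it with probability at least $1/8$, then it is likely. All our events can be decided in polynomial time. We try each of them on polynomially many fresh samples, and we \emph{accept} it if its observed frequency is at least $1-3\eta/4$. Except with exponentially small probability, every likely event is accepted and every accepted event has probability at least $1-\eta$. We assume this from now on.

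For fixed weights, we try to build a \emph{derivation}. Its state consists of a string $U\preceq T$, initially $T_0$, and of a list of arcs, initially empty, each with a \emph{bound}. A string $R$ is \emph{admissible} if $U\preceq R\preceq T$ and, for every listed arc $I$, the value $\per(R[I])$ is at most the bound of $I$. A \emph{claim} adds equations to $U$, lists a new arc, or lowers a bound. The string $T$ will always be admissible.

Once the derivation is finished, we draw a fresh sample $A$, we set $R=T_0+A$, and we \emph{replay} the claims in order. During the replay we add further equations to $R$, called \emph{repairs}, to keep it admissible. We pay for the sample and for the repairs, and not for the equations added to $U$.

Most claims consist of one equation, or of one bound on one arc. Such a claim is \emph{backed} by an event if, whenever the event occurs, every admissible string that satisfies the sample also satisfies the claim. If the event is accepted, then $T$ satisfies the claim, since $T$ is admissible and satisfies all equations. One repair then enforces the claim in $R$: either the claimed equation, or the equation that gives the arc $I$ period $\per(T[I])$. The final sample is independent of the derivation, so this repair is needed with probability at most $\eta$.

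The derivation establishes the following property for decreasing values $\lambda=8\cdot4^j$.

\begin{property}\label{prop:inv}
Every listed arc has length at least $3\lambda$ and bound $\lambda/8$. At most $M\lambda$ distinct $\lambda$-grams of $U$ have no occurrence inside a listed arc.
\end{property}

Initially it holds for the smallest such value with $M\lambda\ge n$. \emph{Phase} $\lambda$ starts from the property for $4\lambda$ and establishes it for $\lambda$, unless it finds a failing test. There are at most $L$ phases, each with $8\le\lambda<n/M$. A phase will list at most $12M+4$ new arcs, so the list always has $O(kL)$ arcs.

During phase $\lambda$, the arcs inherited from the previous phase are \emph{old}, and they start with bound $\lambda/2$. An arc, old or new, is \emph{certified} if its bound is $\lambda/8$. The next two sections describe the two halves of a phase.

\section{Combining random equations and periods}\label{sec:periods}

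The first half of a phase either certifies each old arc or gives it a fixed period that is not much larger than $\lambda$. Let $S=P\lambda$ and $Q=64P^3\lambda$.

For a set $A$ of equations, we define a gain graph \cite{Zaslavsky} $\mathcal{G}(A)$ on the positions, using the string $U$ at the start of the phase. Edges of gain zero join positions that have the same $\lambda$-gram in $U$. The $\lambda$-edges of $A$ are also present, with gain zero. Finally, there is an edge of gain one from $x$ to $x+1$ whenever $[x..x+\lambda]$ lies inside an old arc. Traversing an edge backwards negates its gain. We say that an old arc \emph{belongs} to the component that contains the starting positions of its $\lambda$-grams.

For a component $C$, let $G(C)$ be the greatest common divisor of the gains of its closed walks, with $G(C)=0$ if they are all zero. If some closed walk has nonzero gain, so does a simple cycle, thus $G(C)\le n$.

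\begin{lemma}\label{lem:gain}
If $R$ is admissible and satisfies $A$, then all old arcs that belong to a component $C$ of $\mathcal{G}(A)$ have the same smallest period in $R$, and this period divides $G(C)$.
\end{lemma}
\begin{proof}
An edge of gain zero joins equal $\lambda$-grams of $R$. By Property \ref{prop:fw}, an edge of gain one joins two $\lambda$-grams that have the same smallest period $q$ as the arc around them. The first $q$ letters of the second gram are a rotation by one of the first $q$ letters of the first. Hence $q$ is constant on $C$. A closed walk rotates a primitive string of length $q$ into itself, so its gain is a multiple of $q$.
\end{proof}

Fix a base position in $C$. The gain of a walk from the base gives every position of $C$ a well-defined \emph{residue} modulo $G(C)$, which is an integer if $G(C)=0$. The residues that occur are consecutive. A \emph{cell} is the set of positions of a component that share a residue. Equivalently, two positions are in the same cell iff a walk of gain zero joins them.

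A component is \emph{settled} if $1\le G(C)\le S$. Otherwise it is \emph{small} if it has fewer than $S$ cells, and \emph{large} if it has at least $S$. When edges are added, cells can only merge, and the new value of $G$ divides the old ones. A settled component therefore stays settled. A large component stays large or becomes settled, since $S$ consecutive residues remain distinct modulo zero and modulo any number greater than $S$.

For a large component let $\psi(C)=\lceil\log(G(C)/S)\rceil\in[1..L]$ if $G(C)>0$, and let $\psi(C)=2L$ if $G(C)=0$. For all other components let $\psi(C)=0$. If $N$ is the number of cells in small components, we set
\[
\Phi(A)=\frac{4L}{S}N+\sum_C\psi(C),\qquad \Delta_e=\Phi(A)-\Phi(A\cup\{e\}).
\]
The number of large components is at most $\Phi(A)$. The next lemma shows that the equations of the optimum reduce $\Phi$ even when they are taken one at a time.

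\begin{lemma}\label{lem:drift}
We have $\Delta_e\ge0$ for every $e$, and $\sum_{e\in E^*}\Delta_e\ge\Phi(A)/8-2kL/P$.
\end{lemma}
\begin{proof}
Let $\nu_e\ge0$ be the decrease of $N$ when $e$ is added. For a large component $C$, let $C_e$ be the component that contains it after $e$ is added. Put $d_e(C)=\psi(C)/2$ if $C_e$ contains another large component of $\mathcal{G}(A)$, and $d_e(C)=\psi(C)-\psi(C_e)\ge0$ otherwise.

When several large components merge, the new value of $\psi$ is at most the smallest old one, so it is at most half of their sum. A new large component that contains no previous large component uses up at least $S$ cells of small components. Such components add at most $2L\nu_e/S$ to $\Phi$. Therefore
\begin{equation}\label{eq:one}
\Delta_e\ge\frac{2L}{S}\nu_e+\sum_{C\text{ large}}d_e(C)\ge0.
\end{equation}

Let $\nu=\sum_{e\in E^*}\nu_e$. Call a set of positions \emph{closed} if no $\lambda$-edge of $E^*$ leaves it. By Lemma \ref{lem:components}, at most $k\lambda$ disjoint nonempty sets are closed. If an edge of $e$ leaves a cell of a small component, then adding $e$ either removes that cell from the count $N$ or merges it with another cell of the count. Hence
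\begin{equation}\label{eq:two}
\nu\ge(N-k\lambda)/2.
\end{equation}

Call a large component $C$ \emph{exceptional} if $\sum_{e\in E^*}d_e(C)<\psi(C)/2$. In this case, for every $e\in E^*$, the component $C_e$ is not settled and contains no other large component. Let $G=G(C)$, let $G_e=G(C_e)$, and let $G'$ be the greatest common divisor of $G$ and all $G_e$ with $e\in E^*$. We show that $G'=0$ or $G'>S$. If $G=0$, any nonzero $G_e$ would give $d_e(C)\ge L=\psi(C)/2$, so $G'=0$. If $G>0$, each $G/G_e$ is an integer, thus $d_e(C)\ge\lfloor\log(G/G_e)\rfloor\ge\frac12\log(G/G_e)$. Since $G/G'$ is the least common multiple of these integers,
\[
2\sum_{e\in E^*}d_e(C)\ge\log(G/G').
\]
The left side is an integer smaller than $\lceil\log(G/S)\rceil$, so $G'>S$.

It follows that the residues modulo $G'$ split every exceptional component into at least $S$ classes. Consider a class that is not closed, and an edge of some $e\in E^*$ that leaves it. The other end is not in $C$, because edges of $e$ inside $C$ preserve residues modulo $G_e$. It is not in a settled component or in another large one either. Thus it lies in a cell of a small component, and adding $e$ removes this cell from the count $N$.

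For a fixed $e$, different classes reach different cells. Otherwise a walk of gain zero would join them after adding $e$, which would either merge two large components or make their residues equal modulo $G'$. The number $\xi$ of exceptional components therefore satisfies $S\xi\le k\lambda+\nu$. Together with \eqref{eq:one} and \eqref{eq:two}, this gives
\[
\sum_{e\in E^*}\Delta_e\ \ge\ \frac{2L}{S}\nu+\frac12\sum_C\psi(C)-L\xi
\ \ge\ \frac{L}{2S}N+\frac12\sum_C\psi(C)-\frac{3kL}{2P},
\]
which implies the claim.
\end{proof}

Lemma \ref{lem:drift} will give every long arc a random multiple of its period that is at most $S$. To obtain a claim that does not depend on the sample, we use the following fact, whose proof is in the appendix.

\begin{lemma}\label{lem:gcd}
Let $g_1,\dots,g_t$ be independent and identically distributed in $[1..S]$, and let $g$ be their greatest common divisor. Either the event $g\le\lambda/8$ is likely, or there is a fixed $q\in[1..Q]$ such that the event $g\mid q$ is likely.
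\end{lemma}

\begin{lemma}\label{lem:firsthalf}
In polynomial time we can either find a failing test, or make claims after which every old arc $I$ is certified or satisfies $\per(U[I])\le Q$. Replaying these claims takes $O(k/L)$ repairs in expectation.
\end{lemma}
\begin{proof}
In $\mathcal{G}(\emptyset)$, there are $O(kL)$ components to which an old arc belongs, and each contributes at most $4L$ to $\Phi$. Every other component is a single cell, and it corresponds to a $\lambda$-gram that occurs in no old arc. Such a gram is a prefix of a $4\lambda$-gram with the same property, so there are at most $4M\lambda$ of them. Thus $\Phi(\emptyset)=O(kL^2)$.

Let $\theta=32kL/P$. If $\Phi(A)\ge\theta$, then $a_e=\min(1,16\Delta_e/\Phi(A))$ is a test by Lemma \ref{lem:drift}. Consider the event that no prefix $A$ of a batch yields a failing test of this form. If it is not accepted, we have seen a failing test while trying it, and we return that test. Otherwise it has probability at least $1-\eta$. As long as $\Phi\ge\theta$ and the test does not fail, a draw reduces $\Phi$ by at least $\Phi/(32k)$ in expectation. Since $\Phi$ never increases, its expectation at the end of a batch is at most
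\[
\theta+\eta\,\Phi(\emptyset)+\Bigl(1-\frac1{32k}\Bigr)^{kt}\Phi(\emptyset)=O(k/L^2).
\]

The replay of the phase begins as follows. For every batch $A_i$ of the sample and every large component of $\mathcal{G}(A_i)$, we pick one old arc $I$ that belongs to it, and we add the repair that gives $I$ period $\per(T[I])$. This takes $O(tk/L^2)=O(k/L)$ repairs in expectation.

An old arc with fewer than $S$ occurrences of $\lambda$-grams has length at most $Q$, and it needs no claim. Any other old arc $I$ belongs to a settled or to a large component $C$ of $\mathcal{G}(A_i)$. Let $g_i=G(C)$ in the first case and $g_i=\per(T[I])$ in the second. These values are independent and identically distributed in $[1..S]$. Lemma \ref{lem:gain}, applied to $R$ and to $T$, shows that $\per(R[I])$ divides every $g_i$ after the repairs above. By Property \ref{prop:fw}, this remains true as further letters of $R$ merge.

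One of the events of Lemma \ref{lem:gcd} is accepted. If it is $g\le\lambda/8$, we certify $I$. If it is $g\mid q$, we claim that $I$ has period $q$, which is one equation, or none if $q\ge|I|$. For strings that satisfy the repairs above, such as $T$ and $R$, the claim is backed by the event. All these claims together take $O(\eta kL)$ further repairs in expectation.
\end{proof}

\section{Combining random equations and contexts}\label{sec:frames}

The second half of a phase reduces the number of distinct $\lambda$-grams. We call $U[x-\lambda..x+2\lambda)$ the \emph{frame} at $x$, and $U[x..x+\lambda)$ its \emph{core}. Let $\mathcal{F}$ and $\mathcal{C}$ be the sets of distinct frames and of distinct cores of the current $U$ that occur in no certified arc. As soon as $|\mathcal{C}|\le M\lambda$, we drop the uncertified arcs from the list, and Property \ref{prop:inv} holds.

We first confine $\mathcal{F}$ to a small region. Cut $[1..n]$ into \emph{blocks} of length $\lambda/2$, the last one possibly shorter. For every frame that occurs in no old arc at the start of the phase, take the smallest position $x$ with that frame. Let $X_0$ be the union of the blocks that contain these positions.

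If such an $x$ exceeds $2\lambda$, the $4\lambda$-grams that start in $[x-2\lambda..x-\lambda]$ all contain its frame. They are therefore first occurrences, and they occur in no old arc. At most $4M\lambda$ starting positions have these two properties, and each is counted for at most three blocks. Hence $X_0$ has at most $12M+4$ blocks.

Let $X$ consist of $X_0$ and of the blocks that contain the positions of the first $Q$ frames of every old arc left uncertified by Lemma \ref{lem:firsthalf}. It has $m=O(kLP^3)=O(kL^{10})$ blocks. For the rest of the phase, every frame of $\mathcal{F}$ occurs at a position of $X$. If it occurs in no old arc, it occurs at a position of $X_0$.

Let $V\succeq U$. A frame is \emph{flat} in $V$ if its image has a period at most $\lambda/8$, or if its image occurs in $V$ inside a certified arc. It is \emph{spread} in $V$ if its image is the frame of $V$ at positions in at least $H/8$ blocks of $X$. Both conditions are preserved when letters of $V$ merge. While $|\mathcal{C}|>M\lambda$, we apply any of the following rules, where events refer to $V=U+A$ for a random sample $A$.
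\begin{enumerate}
\item\label{r:share} If an uncertified old arc shares a $\lambda$-gram of $U$ with a certified arc, certify it.
\item\label{r:extend} If two distinct frames inside old arcs have the same core, claim that they are equal.
\item\label{r:pair} If $F,F'\in\mathcal{F}$ have different cores, and the event that they have the same image is accepted, claim that they are equal.
\item\label{r:flat} Suppose that $F$ has its core in $\mathcal{C}$, and the event that $F$ is flat is accepted. If $F$ occurs in an old arc, certify that arc. Otherwise list, as a new certified arc, an occurrence of the frame $F$ at a position of $X_0$.
\item\label{r:spread} Let $\mathcal{Y}\subseteq\mathcal{F}$ be the set of frames for which the event of being spread is accepted. If at least half of $\mathcal{C}$ are cores of frames in $\mathcal{Y}$, claim that any two frames of $\mathcal{Y}$ with the same image in $T$ have equal cores.
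\end{enumerate}

\begin{lemma}\label{lem:cost}
The rules keep $T$ admissible, they are applied polynomially many times, and they list at most $12M+4$ new arcs. Replaying their claims takes $O(k/L)$ repairs in expectation.
\end{lemma}
\begin{proof}
By Property \ref{prop:fw}, the claims of Rules \ref{r:share} and \ref{r:extend} hold in every admissible string, so they need no repair. Each of them certifies an arc or merges letters of $U$.

The claims of Rules \ref{r:pair} and \ref{r:flat} are backed by their events, where we use Property \ref{prop:fw} again when an old arc is certified. Rule \ref{r:pair} is applied at most $2mL$ times, by Lemma \ref{lem:steps}. When Rule \ref{r:flat} lists the frame at $x$, the cores at all positions in the block of $x$ leave $\mathcal{C}$, so this happens at most once per block of $X_0$. Every other application certifies one of the $O(kL)$ old arcs. The two rules therefore take $O(\eta kL^{11})=O(k/L)$ repairs in expectation.

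The claim of Rule \ref{r:spread} holds in $T$ by definition. By Lemma \ref{lem:components}, it turns at least $|\mathcal{C}|/2$ cores into at most $3k\lambda<|\mathcal{C}|/4$. No rule increases $|\mathcal{C}|$, so Rule \ref{r:spread} is applied $O(L)$ times.

To replay one application, fix a position in $X$ for every frame of $\mathcal{Y}$. In every block that contains such positions, choose one of them as the \emph{leader}. We build a set $\mathcal{D}$ of blocks in which every leader has a copy of its frame in $R$. If the frame of a leader is not spread in $R$, we take its own block. As $R\succeq U+A$, this gives at most $\eta m$ blocks in expectation. Every other leader has copies in at least $H/8$ of the $m$ blocks. If there is such a leader, then $m\ge H/8$, and some block always serves a fraction $H/(8m)$ of the leaders not yet served. Choosing blocks greedily thus serves them all with $O(mL/H)$ blocks.

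Every fixed position $x$ is at distance less than $\lambda/2$ from its leader, so the $2\lambda$-gram at $x-\lambda/2$ lies inside the frame of the leader. In $R$ it therefore equals the $2\lambda$-gram at $x'-\lambda/2$, for some $x'$ within distance $\lambda/2$ of a block of $\mathcal{D}$. All these positions $x'$ lie in $3|\mathcal{D}|$ arcs of length $\lambda/2$. While two of them have equal surrounding $2\lambda$-grams in $T$ but different cores in $R$, we add the equation between those $2\lambda$-grams. By Lemma \ref{lem:steps} this stops after at most $6|\mathcal{D}|L$ repairs, and then the claim holds in $R$. Over all applications, the expected number of repairs is $O(L^2(\eta m+mL/H))=O(k/L)$.
\end{proof}

It remains to show that the rules can get stuck only if the weights are bad. The reason is that random equations which rarely equate any fixed pair of frames must keep doubling the groups of equal frames.

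\begin{lemma}\label{lem:stuck}
If $|\mathcal{C}|>M\lambda$ and no rule applies, we can find a failing test in polynomial time.
\end{lemma}
\begin{proof}
At most $4M\lambda$ frames occur in no old arc, by Property \ref{prop:inv} for $4\lambda$. Since Rules \ref{r:share} and \ref{r:extend} do not apply, the other frames of $\mathcal{F}$ have distinct cores, all in $\mathcal{C}$. Thus $|\mathcal{F}|\le5|\mathcal{C}|$.

Let $\mathcal{C}'$ be the set of cores in $\mathcal{C}$ that belong to no frame of $\mathcal{Y}$. Since Rule \ref{r:spread} does not apply, $|\mathcal{C}'|>|\mathcal{C}|/2>6k\lambda$. Say that $e$ \emph{crosses} $W\in\mathcal{C}'$ if one of its $3\lambda$-edges joins an occurrence of a frame with core $W$ to an occurrence of a frame with another core. Let $\cross(e)$ be the number of cores in $\mathcal{C}'$ that $e$ crosses. If no equation of $E^*$ crosses $W$, the occurrences of frames with core $W$ form a union of components of the graph of Lemma \ref{lem:components} for $3\lambda$. This happens for at most $3k\lambda$ cores. Hence $a_e=\min(1,2\,\cross(e)/|\mathcal{C}'|)$ is a test. Assume for a contradiction that it does not fail. Then, over a draw,
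\begin{equation}\label{eq:cross}
\mathbb{E}[\cross(e)]\ge\frac{|\mathcal{C}'|}{4k}\ge\frac{|\mathcal{F}|}{40k}.
\end{equation}

For $F\in\mathcal{F}$ and $V\succeq U$, let $\size_V(F)=H$ if the image of $F$ occurs in a certified arc. Otherwise let $\size_V(F)$ be the number of frames of $\mathcal{F}$ with the same image as $F$, capped at $H$. We follow the sum $\Psi=\sum_{F\in\mathcal{F}}\log\size_V(F)$ as the equations of one batch are added to $V=U$. No term ever decreases, and $0\le\Psi\le|\mathcal{F}|\log H$.

If $F$ is not flat, the occurrences of its image are more than $\lambda/8$ apart, so a block holds at most four of them. If $F$ is not spread either, then $\size_V(F)\le H/2$.

For every equation $e$ we fix a set of disjoint pairs of frames of $U$. Group all frames of $U$ by their image in $U+\{e\}$. For every core that $e$ crosses, choose a frame with that core whose group also contains another core. In a group with several chosen frames, pair them with each other, leaving at most one out. In a group with one chosen frame, pair it with a frame that has a different core. We obtain at least $\cross(e)/3$ disjoint pairs $(F,F')$. In each pair the core of $F$ is in $\mathcal{C}'$, the core of $F'$ is different, and $e$ makes the two frames equal. The pairs depend only on $e$ and on the state of the derivation.

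Let $V$ result from a prefix of the batch, and let $e$ be the next draw, which is independent of $V$. Fix $e$ and one of its pairs $(F,F')$. Consider three events: $F$ is flat in $V$; $F$ is spread in $V$; $F'$ is in $\mathcal{F}$ and has the same image as $F$ in $V$. Each has probability less than $1/8$. Otherwise it would be likely for a sample, and then Rule \ref{r:flat} would apply, or $F$ would be in $\mathcal{Y}$, or Rule \ref{r:pair} would apply.

With probability at least $5/8$ none of the three events occurs, and in particular $\size_V(F)\le H/2$. If the image of $F'$ occurs in a certified arc, adding $e$ raises the size of $F$ to $H$. Otherwise $F'\in\mathcal{F}$, and adding $e$ merges two different groups, so the size of $F$ or of $F'$ at least doubles. The pairs are disjoint, thus by \eqref{eq:cross} every draw increases $\Psi$ in expectation by at least
\[
\frac58\cdot\frac13\cdot\frac{|\mathcal{F}|}{40k}=\frac{|\mathcal{F}|}{192k}.
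\]
After the $kt$ draws of the batch we have $\mathbb{E}[\Psi]\ge t|\mathcal{F}|/192$. This exceeds $|\mathcal{F}|\log H$ when $c$ is large enough, a contradiction.
\end{proof}

Putting the two halves together, we obtain our main result:

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given a string of length $n$, outputs a bidirectional macro scheme for it. With probability $1-2^{-\Omega(n)}$ the scheme has $O(b(\log\log n)^2)$ phrases.
\end{theorem}
\begin{proof}
Suppose first that $b\le k\le2b$. We run the phases. Whenever Lemma \ref{lem:firsthalf} or Lemma \ref{lem:stuck} returns a failing test, we update the weights and start a new derivation. By Lemma \ref{lem:weights}, some derivation finishes after $O(k\log n)$ restarts. All tests are rational, so the weights have polynomially many bits.

We then draw a fresh sample and replay this derivation. The sample has $kt^2$ equations. By Lemmas \ref{lem:firsthalf} and \ref{lem:cost}, the at most $L$ phases take $O(k)$ repairs in expectation. The resulting string $R$ is admissible for a state that satisfies Property \ref{prop:inv} with $\lambda=8$. Each of the $O(kL)$ listed arcs has period one in $R$. Every letter of $R$ that occurs in no such arc starts one of at most $8M$ distinct $8$-grams. Thus $R$ has $O(kL)$ distinct letters.

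We finish greedily, as in \cite{Wolsey,SB26b}. The number of letters of $R$ removed by a set of equations is a rank in a graphic matroid, so it is subadditive. Since $R+E^*=T$, if $R$ has $\kappa>\sigma$ letters then some equation removes at least $(\kappa-\sigma)/k$ of them. Adding the best equation $O(k\log L)$ times brings $\kappa-\sigma$ down to $k$, and at most $k$ more equations bring it to zero. We now have a complete set of expected size $O(kt^2)$, and Lemma \ref{lem:convert} turns it into a macro scheme. By Markov's inequality, the scheme has $O(b(\log\log n)^2)$ phrases with probability at least $1/2$.

As $b$ is unknown, we run this procedure $n$ times for every power of two $k\le2n$, and we stop any run that exceeds the polynomial time bound. We check the resulting schemes and return the smallest valid one, or $n$ explicit letters if there is none.
\end{proof}

\section{Combining random positions and orthogonal ranges}\label{sec:attractors}

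A single sample also suffices for attractors, by a more direct argument. In this section $T$ is not circular. We first describe the positions that cover a substring geometrically. The construction uses the grid of LZ77 indexes \cite{KU}, anchored as in string synchronizing sets \cite{KK19}.

\begin{lemma}\label{lem:geometry}
There are finite sets of points in $\mathbb{R}^3$, labeled by positions of $T$, such that every position labels $O(1)$ points in each set and $O(L^2)$ points in total. For every substring $W$, the positions that cover $W$ are exactly the labels returned by at most four queries, each with an axis-parallel box on one of the sets.
\end{lemma}
\begin{proof}
For $\ell\in\{3,6,12,\dots\}$, call an $\ell$-gram \emph{periodic} if it has a period at most $\ell/3$. A nonperiodic $\ell$-gram is an \emph{anchor} if its prefix or its suffix of length $\ell-1$ has such a period. Every other nonperiodic $\ell$-gram becomes an anchor independently with probability $\min(1,c'L/\ell)$, for a large constant $c'$. We also let all letters be anchors, with $\ell=1$.

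Consider a window of $\ell/3$ consecutive starting positions. By the theorem of Fine and Wilf, it holds at most one anchor of the prefix kind and one of the suffix kind. Its nonperiodic $\ell$-grams are distinct. By Chernoff bounds we can therefore fix the random choices so that every window holds $O(L)$ anchors, and holds at least one if all its $\ell$-grams are nonperiodic.

We create one set for every anchor, of length $\ell$ say. For every occurrence of the anchor at $i$ and every $x$ with $|x-i|\le6\ell$, the set has a point labeled $x$. Its coordinates are the rank of the reverse of $T[1..i)$ among reversed prefixes, the rank of $T[i..n]$ among suffixes, and $x-i$. Occurrences of one anchor are more than $\ell/3$ apart, so the bounds on labels hold. Suppose that $|W|\le6\ell$ and $W=W'W''$, where $W''$ starts with the anchor. Then $x$ covers $W$ iff, for some $i$, $T[1..i)$ ends with $W'$, $T[i..n]$ starts with $W''$, and $-|W'|\le x-i<|W''|$. This is one box.

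If $|W|<6$ we use $\ell=1$. Otherwise we choose $\ell$ with $2\ell\le|W|<4\ell$. If $W$ contains no anchor of length $\ell$, then all its $\ell$-grams are periodic, and $q=\per(W)\le|W|/6$ by Property \ref{prop:fw}. Every occurrence of $W$ then lies in a \emph{run}, by which we mean a maximal substring $T[i..j]$ with smallest period $q$ and length at least $6q$. A run that contains $x$ has at least $3q$ positions on one side of $x$, counting $x$. By Fine and Wilf, two different runs that do so on the same side have periods that differ by a factor greater than two. Hence $x$ lies in $O(L)$ runs, and in at most two for each period.

For every period string, up to rotation, fix a two-sided infinite repetition of it and create one set. For a run $T[i..j]$ with this period string, let $d$ be the shift that aligns it with the repetition and gives $0\le i-d<q$. For every $x\in[i..j-q]$ add the point $(i-d,x-d,j-d)$ with label $x$. Consecutive occurrences of $W$ in the run overlap, and the last one ends after $j-q$. Thus $x$ lies in one of them iff
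\[
i-d\le f\le x-d\qquad\text{and}\qquad f+|W|-1\le j-d
\]
for one of the two positions $f\in[0..2q)$ at which $W$ occurs in the repetition. These are two boxes. The last $q$ positions of the runs are handled symmetrically, with a second set and two more boxes.
\end{proof}

The next lemma uses the decomposition of boxes from \cite{AES}.

\begin{lemma}\label{lem:boxes}
Given $N\ge2$ points in $\mathbb{R}^3$ and an integer $K\ge1$, there are $O(NK^2\log^3N)$ subsets of $K$ points such that every axis-parallel box with at least $8K$ points contains one of them.
\end{lemma}
\begin{proof}
Break ties between coordinates arbitrarily. A three-level range tree has canonical subsets of total size $O(N\log^3N)$. Splitting a box at one tree node per level cuts it into at most eight parts, each the intersection of an orthant with a canonical subset. One part has at least $K$ points, and we shrink its orthant until it has exactly $K$. By the Clarkson--Shor bound for orthants in $\mathbb{R}^3$ \cite{CS,AES}, orthants cut only $O(N'K^2)$ distinct subsets of size $K$ from a set of $N'$ points.
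\end{proof}

\begin{theorem}
There is a randomized polynomial-time algorithm that, given a string of length $n$, outputs an attractor for it. With probability $1-2^{-\Omega(n)}$ the attractor has $O(\gamma\log\log n)$ positions.
\end{theorem}
\begin{proof}
By linear programming, find nonnegative weights on the positions, of smallest total $\gamma^*\le\gamma$, such that every substring is covered by weight at least one. Draw $N_0=\lceil c\gamma^*\log L\rceil$ positions independently in proportion to these weights. Cover the remaining substrings with the greedy algorithm for set cover, which has ratio $O(L)$.

For the analysis, view the draws as a uniformly random subset of $N=\lceil c'\gamma^*L\rceil$ draws, for a large constant $c'$. With probability at least $9/10$, every substring is covered by at least $c'L/2$ of the $N$ draws. Condition on such an outcome. Replace every point of Lemma \ref{lem:geometry} with one copy for each draw of its label, which gives $O(NL^2)$ points, and apply Lemma \ref{lem:boxes} to each set with $K=\lfloor c'L/64\rfloor$. We obtain $O(\gamma L^8)$ groups of $\Omega(L)$ distinct draws each, such that every substring is covered by all the draws of some group.

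The random subset misses a given group with probability at most $(1-N_0/N)^{\Omega(L)}$, which is at most $L^{-9}$ if $c$ is large enough. One position per missed group covers all remaining substrings, and the expected number of missed groups is $O(\gamma/L)$. The greedy algorithm therefore adds $O(\gamma)$ positions in expectation. We repeat the procedure $n$ times and keep the smallest attractor.
\end{proof}

\newpage
\section*{Appendix}

\subsection*{Proof of Lemma \ref{lem:convert}}

\begin{proof}
Split every equation into at most three that do not wrap around, and write each as $(i,j,\ell)$ with $i<j$. Scan all edges $\{i+h,j+h\}$ with $0\le h<\ell$ by decreasing $\ell-h$, breaking ties by a fixed order of the equations. Keep an edge unless earlier edges already connect its endpoints. If edge $h$ of an equation is discarded and $h+1<\ell$, then shifting the connecting path by one position shows that edge $h+1$ is discarded too. Thus the kept edges are those of at most $3|E|$ shortened equations. They form a forest with one tree per letter of $T$.

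A \emph{break} of a permutation $\pi$ is a position $x<n$ with $\pi(x+1)\ne\pi(x)+1$. We associate a permutation with each shortened equation $(i,j,\ell)$. If its two sides are disjoint, the permutation swaps them. Otherwise let $d=j-i$. The permutation sends $x$ to $x+d$ for $x\in[i..i+\ell)$, and it sends each of the next $d$ positions to the position of $[i..j)$ congruent to it modulo $d$. In both cases it has at most four breaks, and it is a product of the transpositions given by the edges of the equation.

Let $\pi$ be the product of all these permutations. The number of breaks is subadditive under composition, so $\pi$ has at most $12|E|$ breaks. Multiplying by a transposition whose endpoints lie in different cycles joins those cycles, so the cycles of $\pi$ are the trees of the forest. Cut $T$ after every break, make one position of every cycle an explicit letter, and let every other phrase copy its image under $\pi$. Every position reaches the explicit letter of its cycle, and there are at most $12|E|+2\sigma+1$ phrases.
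\end{proof}

\subsection*{Proof of Lemma \ref{lem:gcd}}

\begin{proof}
If $\gcd(g_1,g_2)\le\lambda/8$ with probability at least $1/8$, then $g>\lambda/8$ has probability at most $(7/8)^{\lfloor t/2\rfloor}\le\eta/2$. Otherwise there is a fixed $g_0\in[1..S]$ such that $\gcd(g_0,g_i)>\lambda/8$ with probability at least $7/8$. Call $i$ \emph{good} in this case. Let $u_i=g_i/\gcd(g_0,g_i)$. Then $g_i$ divides $g_0u_i$, and $u_i<8P$ if $i$ is good.

For every prime $p$, let $v_p\ge0$ be the largest exponent such that, with probability at least $1/2$, index $1$ is good and $p^{v_p}$ divides $u_1$. Let $u=\prod_pp^{v_p}$. Then
\[
\tfrac12\log u=\sum_p\tfrac12v_p\log p\le\mathbb{E}\bigl[\mathbf{1}_{\{1\text{ is good}\}}\log u_1\bigr]\le\log(8P),
\]
so $q=g_0u\le64P^2S=Q$.

For a fixed prime $p$, each index $i$ is good and has $p^{v_p+1}\nmid u_i$ with probability at least $7/8-1/2=3/8$. Except with probability $8P(5/8)^t\le\eta/2$, such an index exists for every prime $p<8P$. No larger prime divides a good $u_i$. In this case the greatest common divisor of the good $u_i$ divides $u$, and hence $g$ divides $q$.
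\end{proof}

\end{document}
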